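\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sm}{\operatorname{sm}}

\title{Convex Rates for Nonconvex Programming\\ via Learned Descent Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unified first-order methods minimize a convex function at a fast rate, but on a nonconvex function they only approach stationarity at the rate of gradient descent. We show that fast global rates do not require the objective to be convex. It is enough that the \emph{family} of possible objectives be convex. If a family of functions on $\R^n$ with H\"older continuous gradients is closed under averaging, and its nearly stationary points are nearly optimal, then every member can be minimized globally with $\tO(n^2)$ oracle calls. Accuracy and conditioning enter only through logarithms, and the exponent $2$ is optimal for deterministic methods. The method learns a vector field along which the objective decreases, and tests each candidate by bisection along one of its orbits. The same idea gives two explicit algorithms. One is parameter free and attains the optimal convex rate, up to a logarithm, whenever the unknown field lies in a given Hilbert space. The other minimizes nonsmooth nonconvex functions to high accuracy in polynomial time whenever the unknown field is a polynomial of fixed degree and moderate size.
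\end{abstract}

\noindent{\bf Keywords:} nonconvex optimization, uniformly optimal methods, invexity, hidden convexity, cutting-plane methods, oracle complexity

\noindent{\bf AMS subject classification:} 90C26, 90C60, 90C30, 68Q25

\section{Introduction}

We study the problem
\begin{equation}\label{NLP}
f^*:=\min_{x\in\R^n}f(x),
\end{equation}
where $f$ may be nonconvex and an oracle returns $f(x)$ and the gradient $f'(x)$. Except in Subsection~\ref{sec_poly}, we assume that for some $H>0$ and $\nu\in(0,1]$,
\begin{equation}\label{holder}
\|f'(y)-f'(x)\|\le H\|y-x\|^\nu\qquad\forall x,y\in\R^n.
\end{equation}
Fix a starting point $x_0$, let $S_0=\{x:f(x)\le f(x_0)\}$, and let $\Delta\ge f(x_0)-f^*$. A point $x$ is an \emph{$\epsilon$-solution} if $f(x)\le f^*+\epsilon$.

For convex $f$, the cutting-plane methods find an $\epsilon$-solution with $O(n\ln(1/\epsilon))$ oracle calls, and the optimal dimension-free complexity is of order $\epsilon^{-2/(1+3\nu)}$ \cite{NY}. Lan \cite{Lan} and Nesterov \cite{Nes} attained the latter without knowing $H$ or $\nu$. Ghadimi, Lan and Zhang \cite{GLZ} added a monotone gradient step to such methods. Their algorithms keep the optimal convex rate, and for any $f$ they find a point with $\|f'(x)\|\le s$ in a number of iterations of order
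\begin{equation}\label{defK}
K=K(s):=H^{1/\nu}\Delta\,s^{-(1+\nu)/\nu}.
\end{equation}
For $\nu=1$ this bound is now known to be optimal in high dimension \cite{CDHS}, and a power of $1/s$ is needed even in the plane \cite{Vav}.

These results leave a wide gap between convex functions and all others. Many nonconvex problems fall into it, because their stationary points are globally optimal or nearly so. We call $f$ \emph{$(\epsilon,s)$-benign} if
\begin{equation}\label{benign}
x\in S_0\ \text{ and }\ \|f'(x)\|<s\quad\Longrightarrow\quad f(x)\le f^*+\epsilon .
\end{equation}
This is a quantitative form of invexity \cite{Han,BM}. The general way to use \eqref{benign} is to look for a small gradient, at the cost \eqref{defK}. Convex rates have been recovered for particular classes, such as star-convex and quasar-convex functions \cite{LV,HSS} and geodesically convex functions \cite{Rus}. In these classes the shape of the path to a minimizer is prescribed. The same is true of the methods for invex functions in \cite{BSH}, which are built from a given kernel. For nonsmooth functions that become convex after an unknown change of variables, the subgradient method has complexity $\tO(\epsilon^{-3})$ \cite{FHH}. We ask which benign problems can be solved at convex rates, and whether the paths to the minimizer have to be known.

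Our contribution has three parts. First, we prove that convexity of the problem class suffices. Let $\cF$ be \emph{any} convex set of $(\epsilon,s)$-benign functions with minimizers in a ball. For every $\eta>0$, an $(\epsilon+\eta)$-solution can be found with
\begin{equation}\label{mainbound}
\tO\Big(\min\Big\{n^2,\ n^{\frac{1+\nu}{1+2\nu}}K^{\frac{\nu}{1+2\nu}}\Big\}\Big)
\end{equation}
oracle calls (Theorem~\ref{thm_family}). For $\nu=1$ the second term is $n^{2/3}K^{1/3}$. Thus the function value that stationarity guarantees can be reached with only logarithmic dependence on $1/s$. This result concerns oracle calls, and does not bound the other computations.

Second, we give explicit methods for functions that satisfy
\begin{equation}\label{cert}
f(x)-f^*\le\ip{f'(x)}{v(x)}\qquad\forall x\in S_0
\end{equation}
for some \emph{unknown} vector field $v$. Convex functions are the case $v(x)=x-x^*$. If $v$ has norm at most $B$ in a given Hilbert space of fields, a parameter-free method has error $O(HB^{1+\nu}k^{-(1+3\nu)/2})$ after $k$ iterations, and it keeps the guarantee \eqref{defK} for every $f$ (Theorem~\ref{thm_hilbert}). If $v$ is a polynomial of fixed degree, a cutting-plane method runs in time polynomial in $n$, the size of the coefficients and $\ln(1/\epsilon)$, even when $f$ is nonsmooth (Theorem~\ref{thm_poly}).

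Third, we prove lower bounds for deterministic methods (Theorem~\ref{thm_lower}). Some convex families with polynomially bounded parameters need $\Omega(n^2/\ln n)$ calls. The price of passing from convex functions to convex families is therefore a factor $n$, up to logarithms. The exponents $2/3$ and $1/3$ are also optimal in the more general Theorem~\ref{thm_list}, from which \eqref{mainbound} is derived.

Several ingredients have precedents. The separation argument in Theorem~\ref{thm_family} is a quantitative relative of the characterization of finite families with a common invexity kernel by Mart\'inez-Legaz \cite{ML}. It is also close in spirit to Roughgarden's robust price of anarchy \cite{Rou}. Centerpoints give polynomial query bounds on Hadamard manifolds \cite{Rus}, and a related balancing argument does so for contraction maps \cite{CLY}. Bisection along a \emph{segment} replaces convexity in \cite{HSS}. Our way of balancing gradient steps against the depth of cuts follows Mart\'inez-Rubio, Bullins, Guzm\'an and Molina \cite{MBGM}, who obtained a cubic rate for convex functions on the $\ell_1$ ball. Learning over vector fields is used to compute equilibria \cite{Ahu,AFSZ,EVI}. The closest such result is that of Zhang et al.\ \cite{EVI}. They solve expected variational inequalities for affine fields in polynomial time, using a fixed point of each candidate, and prove that the problem for general operators is PPAD-hard for quadratic fields. Our search along orbits uses function values in place of fixed points, which lets us handle nonlinear and even discontinuous fields.

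Section~\ref{sec_generic} describes the generic method, and Section~\ref{sec_family} applies it to convex families. The explicit methods are in Section~\ref{sec_explicit} and the lower bounds in Section~\ref{sec_lower}.

{\bf Notation.} The norm is Euclidean unless indicated, $\cB(x,R)$ is a closed ball, and $[m]=\{1,\dots,m\}$. A \emph{field} is any map from $\R^n$ to $\R^n$, not necessarily continuous. For our bounds, $\tO(T)$ stands for $1+T$ times a polynomial in $1/\nu$ and the logarithms of the problem parameters.

\section{A generic learned-field gradient method}\label{sec_generic}

This section isolates the part shared by our methods for differentiable problems. We will use the following consequence of \eqref{holder}:
\begin{equation}\label{upper}
f(y)\le f(x)+\ip{f'(x)}{y-x}+H\|y-x\|^{1+\nu}.
\end{equation}

\begin{algorithm}[H]
\caption{The learned-field gradient (LFG) method}\label{alg}
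\begin{algorithmic}
\STATE Input: $x_0$, a tolerance $\delta>0$, and a rule for choosing fields. Set $h=1$ and $k=1$.
\STATE 1. Obtain a bounded field $u_k$ from the rule.
\STATE 2. \emph{Orbit search.} Define $z_0=x_{k-1}$ and $z_{i+1}=z_i-hu_k(z_i)$. Call $i$ admissible if
\[
f(z_i)\le f(z_0)-ih\delta/2 .
\]
Test $i=1,2,4,\dots$ until an index is inadmissible. Then bisect to find an admissible $i\ge0$ such that $i+1$ is inadmissible. If $\ip{f'(z_i)}{u_k(z_i)}>\delta$, halve $h$ and repeat this step. Otherwise set $y_k=z_i$ and $g_k=f'(y_k)$.
\STATE 3. \emph{Gradient step.} If $\|g_k\|\le\delta$, stop and return $y_k$. Otherwise, by doubling or halving from $t=1$, find $t$ such that
\begin{equation}\label{armijo}
f(y_k-tg_k/\|g_k\|)\le f(y_k)-t\|g_k\|/2
\end{equation}
holds for $t$ and fails for $2t$. Set $x_k=y_k-tg_k/\|g_k\|$.
\STATE 4. Report $(y_k,g_k)$ to the rule, increase $k$ by one, and go to step 1.
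\end{algorithmic}
\end{algorithm}

Two remarks explain the design. First, step 2 finds a point, no worse than the current one, at which the candidate field fails to produce descent. The gradient there is a counterexample from which the rule can learn. The orbit may be very long, but it is computed without the oracle, which sees only logarithmically many of its points. Second, step 3 is a monotone gradient step as in \cite{GLZ}. It keeps the gradients small on average, and small gradients will be the most informative counterexamples.

We call an iteration \emph{complete} if it reaches step 4, and write $e_k=f(x_k)-f^*$.

\begin{lemma}\label{lem}
Suppose that $\|u_k(x)\|\le M$ for all $x$ and all $k\le T$, where $M\ge1$. Put
\[
\Lambda=\ln(3+\Delta/\delta)+\nu^{-1}\ln(3+HM^2/\delta).
\]
\begin{itemize}
\item[a)] The first $T$ iterations use $O((T+\Lambda)\Lambda)$ oracle calls. They satisfy $f(y_k)\le f(x_{k-1})$ and $\ip{g_k}{u_k(y_k)}\le\delta$.
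\item[b)] Every complete iteration satisfies
\begin{equation}\label{decrease}
f(y_k)-f(x_k)\ge\tfrac14(2H)^{-1/\nu}\|g_k\|^{(1+\nu)/\nu}.
\end{equation}
In particular, at most $2^{2+1/\nu}K(\delta)$ iterations are complete.
\item[c)] If $I$ is a nonempty set of complete iterations, all with index greater than $l$, then
\begin{equation}\label{harmonic}
\sum_{k\in I}\frac1{\|g_k\|}\ge
\frac{|I|^{\frac{1+2\nu}{1+\nu}}}{4H^{\frac1{1+\nu}}e_l^{\frac{\nu}{1+\nu}}}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We begin with a). The index $0$ is admissible, and no index above $2\Delta/(h\delta)$ is. Bisection keeps an admissible left end and an inadmissible right end. So one pass of step 2 takes $O(\ln(3+\Delta/(h\delta)))$ calls. The index found satisfies $f(z_{i+1})-f(z_i)>-h\delta/2$, and \eqref{upper} gives
\[
\ip{f'(z_i)}{u_k(z_i)}<\delta/2+Hh^\nu M^{1+\nu}.
\]
The pass is therefore accepted once $h^\nu\le\delta/(2HM^2)$. Hence $h$ is halved $O(\Lambda)$ times in total, and each pass takes $O(\Lambda)$ calls. In step 3, \eqref{armijo} holds if $t\le(\|g_k\|/2H)^{1/\nu}$, by \eqref{upper}, and it fails if $t>2\Delta/\delta$. This step also takes $O(\Lambda)$ calls. The two inequalities in a) hold by construction.

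Since \eqref{armijo} fails for $2t$, we have $2t>(\|g_k\|/2H)^{1/\nu}$. This proves \eqref{decrease}, and summing it gives the rest of b).

For c), put $\alpha=(1+\nu)/\nu$. By \eqref{decrease}, $\sum_{k\in I}\|g_k\|^\alpha\le4(2H)^{1/\nu}e_l$. The harmonic mean of the numbers $\|g_k\|$ is at most their power mean of order $\alpha$. Since $4^{1/\alpha}2^{1/(1+\nu)}\le4$, we obtain \eqref{harmonic}.
\end{proof}

\section{Convex families of nonconvex functions}\label{sec_family}

We call $u$ an \emph{$(\epsilon,s)$-descent field} for $f$ if $\|u(x)\|\le1$ for all $x$ and
\begin{equation}\label{descent}
\ip{f'(x)}{u(x)}\ge s\qquad\text{for every $x\in S_0$ with }f(x)>f^*+\epsilon .
\end{equation}
Every $(\epsilon,s)$-benign function has one, namely its normalized gradient. We first show that $f$ is easy to minimize if a descent field for it belongs to a known list, even an exponentially long one. We then construct such a list for any convex family.

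Recall the centerpoint theorem \cite[Section 1.4]{Mat}. For every finite multiset in $\R^n$ there is a point such that each closed halfspace containing it contains at least a fraction $1/(n+1)$ of the multiset. Such a \emph{centerpoint} lies in the convex hull of the multiset.

Given fields $u^1,\dots,u^N$ bounded by one, run Algorithm~\ref{alg} with $\delta=s/2$ and the following \emph{elimination rule}. Start from $J_0=[N]$. For each $x$, let $u_k(x)$ be a centerpoint of the vectors $u^j(x)$, $j\in J_{k-1}$, if $k$ is odd, and their mean if $k$ is even. Set
\[
J_k=\{j\in J_{k-1}:\ip{g_k}{u^j(y_k)}\ge s\},
\]
and stop with output $x_k$ if $J_k$ is empty.

\begin{theorem}\label{thm_list}
Suppose that one of $u^1,\dots,u^N$ is an $(\epsilon,s)$-descent field for $f$. Then the LFG method with the elimination rule returns an $\epsilon$-solution after at most
\begin{equation}\label{listbound}
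2+32\min\Big\{n\ln N,\ (\ln N)^{\frac{1+\nu}{1+2\nu}}K(s)^{\frac\nu{1+2\nu}}\Big\}
\end{equation}
iterations. Lemma~\ref{lem}.a), with $M=1$, bounds the number of oracle calls.
\end{theorem}

\begin{proof}
All $y_k$ lie in $S_0$. If the method stops in step 3, then $\|g_k\|<s$, so $y_k$ is an $\epsilon$-solution by \eqref{descent}. If it stops with an empty list, then the descent field was removed at some $y_k$. That point is an $\epsilon$-solution, and the output is no worse.

Suppose that iterations $1,\dots,T$ are complete and $J_T\ne\emptyset$. Then $\|g_k\|\ge s$ for $k\le T$. Let $\alpha_k$ be the fraction of $J_{k-1}$ removed in iteration $k$. For odd $k$, the halfspace $\{u:\ip{g_k}{u}\le s/2\}$ contains the centerpoint, so $\alpha_k\ge1/(n+1)$. For even $k$,
\[
s/2\ge\ip{g_k}{u_k(y_k)}\ge(1-\alpha_k)s-\alpha_k\|g_k\|,
\]
so $\alpha_k\ge s/(4\|g_k\|)$. Also $1\le|J_T|\le N\exp(-\sum_{k\le T}\alpha_k)$. The odd iterations now give $T\le2(n+1)\ln N$. The even iterations and \eqref{harmonic} give
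\[
\lfloor T/2\rfloor^{\frac{1+2\nu}{1+\nu}}
\le16\ln N\cdot H^{\frac1{1+\nu}}\Delta^{\frac\nu{1+\nu}}/s
=16\ln N\cdot K(s)^{\frac\nu{1+\nu}}.
\]
At most one further iteration is started after the last such $T$, and \eqref{listbound} follows.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm_family}
Let $\cF$ be a convex set of functions on $\R^n$. Suppose that every member satisfies \eqref{holder}, has a minimizer in $\cB(x_0,R)$, and is $(\epsilon,s)$-benign. Let $\eta>0$.
\begin{itemize}
\item[a)] There is a list of $N\le(1+2R(H/\eta)^{1/(1+\nu)})^n$ fields that contains an $(\epsilon+\eta,s)$-descent field for every $f\in\cF$.
\item[b)] A deterministic method, depending only on $\cF$ and these parameters, finds an $(\epsilon+\eta)$-solution for every $f\in\cF$ within the number of oracle calls in \eqref{mainbound}.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\rho=(\eta/H)^{1/(1+\nu)}$. By the usual volume bound, $\cB(x_0,R)$ has a $\rho$-net $y^1,\dots,y^N$ of the stated size. For each $j$ and $x$ define
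\[
C_j(x)=\{f'(x):\ f\in\cF,\ \ f(y^j)+\epsilon<f(x)\le f(x_0)\}.
\]
The two inequalities are linear in $f$, and so is the map $f\mapsto f'(x)$. Hence $C_j(x)$ is convex. Since $f(y^j)\ge f^*$, \eqref{benign} shows that all its elements have norm at least $s$.

If $C_j(x)$ is empty, set $u^j(x)=0$. Otherwise let $p$ be the point of least norm in its closure, and set $u^j(x)=p/\|p\|$. The optimality condition for $p$ gives
\begin{equation}\label{sep}
\ip{g}{u^j(x)}\ge\|p\|\ge s\qquad\forall g\in C_j(x).
\end{equation}

Given $f\in\cF$, choose $y^j$ within distance $\rho$ of a minimizer. Then $f(y^j)\le f^*+\eta$ by \eqref{upper}. If $x\in S_0$ and $f(x)>f^*+\epsilon+\eta$, then $f'(x)\in C_j(x)$, and \eqref{sep} applies. This proves a). Part b) follows from Theorem~\ref{thm_list}, since $\ln N=\tO(n)$ and $f(x_0)-f^*\le HR^{1+\nu}$.
\end{proof}

Restarting gives a consequence for the Polyak--\L ojasiewicz condition.

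\begin{corollary}\label{cor}
Let $\cF$ be a convex set of functions that satisfy \eqref{holder} with $\nu=1$, have a minimizer in $\cB(x_0,R)$, and satisfy $\|f'(x)\|^2\ge2\mu(f(x)-f^*)$ on $S_0$. Put $\kappa=H/\mu$. Then an $\epsilon$-solution can be found with $\tO(\min\{n^2,n^{2/3}\kappa^{1/3}\})$ oracle calls.
\end{corollary}

\begin{proof}
For every $\Gamma>0$, the members are $(\Gamma/4,\sqrt{\mu\Gamma/2})$-benign. Use the list of Theorem~\ref{thm_family}.a) with $\eta=\Gamma/4$, and start the method at a $\Gamma$-solution in $S_0$. It returns a $\Gamma/2$-solution in $S_0$, and here $K=2\kappa$. Repeat this, starting from $\Gamma=HR^2$.
\end{proof}

We comment on the scope of these results. First, the class of all Polyak--\L ojasiewicz functions is not convex, and in high dimension it requires $\Omega(\kappa)$ calls \cite{YFL}. Corollary~\ref{cor} improves on gradient descent for every convex subclass once $\kappa$ is large compared with $n$.

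Second, convex families arise whenever a landscape property is proved independently of the data distribution. If the expected loss $\mathbb E_\xi\,\ell(x;\xi)$ is benign for every distribution of $\xi$ on a given set, these expected losses form a convex family. The functions that are invex with respect to one fixed kernel also form a convex set. So do the geodesically convex functions of any fixed metric, with no condition on its curvature. The members need not share a minimizer.

Third, Theorem~\ref{thm_list} allows the family itself to be unknown. Suppose that a descent field belongs to a family indexed by a ball in $\R^p$, with Lipschitz dependence on the index, uniformly in $x$. Gradients are bounded on $S_0$, as in \eqref{decrease}. A net with $\ln N=\tO(p)$ therefore contains an $(\epsilon,s/2)$-descent field, and $\tO(np)$ calls suffice. For example, let $f=\phi\circ c$, where $\phi$ is an arbitrary convex function and $c$ is a diffeomorphism. Then \eqref{cert} holds with
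\begin{equation}\label{hidden}
v(x)=c'(x)^{-1}\big(c(x)-c(x^*)\big).
\end{equation}
Only the parameters of $c$ and the point $x^*$ have to be learned, however complicated $\phi$ is.

\section{Parameter-free and polynomial-time methods}\label{sec_explicit}

The elimination rule is not meant to be implemented. When the candidate fields form a linear space, however, \eqref{cert} is a system of linear inequalities in the unknown field, and standard algorithms for such systems can serve as the rule.

\subsection{A uniformly optimal method for a Hilbert space of fields}

Let $\Theta$ be a Hilbert space. For each $x$, let $\Phi(x):\Theta\to\R^n$ be a linear map of norm at most one, with adjoint $\Phi(x)^*$. The \emph{perceptron rule} starts from $\theta_0=0$ and sets
\begin{equation}\label{perceptron}
u_k(x)=\Phi(x)\theta_{k-1},\qquad
\theta_k=\theta_{k-1}+\Phi(y_k)^*g_k/\|g_k\|.
\end{equation}

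\begin{theorem}\label{thm_hilbert}
Run the LFG method with the rule \eqref{perceptron} and any $\delta>0$.
\begin{itemize}
\item[a)] For every $f$ satisfying \eqref{holder}, the method returns a point with $\|f'(y)\|\le\delta$ within $1+2^{2+1/\nu}K(\delta)$ iterations. The first $k$ iterations use $\tO(k)$ oracle calls.
\item[b)] Suppose that \eqref{cert} holds with $v(x)=\Phi(x)\theta^*$ for some $\|\theta^*\|\le B$. Then the returned point is a $B\delta$-solution, and every complete iteration $k$ satisfies
\begin{equation}\label{rate}
f(x_k)-f^*\le\frac{6400\,HB^{1+\nu}}{k^{(1+3\nu)/2}}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
In a complete iteration, $\ip{g_k}{\Phi(y_k)\theta_{k-1}}\le\delta<\|g_k\|$. Hence $\|\theta_k\|^2\le\|\theta_{k-1}\|^2+3$, and $\|\theta_k\|\le\sqrt{3k}$. Part a) follows from Lemma~\ref{lem} with $M=\sqrt{3k}$.

The first claim of b) is immediate from \eqref{cert}. For the second, the classical perceptron argument \cite{Nov} gives
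\[
\sum_{i\le k}\frac{f(y_i)-f^*}{\|g_i\|}\le\ip{\theta_k}{\theta^*}\le B\sqrt{3k}.
\]
Take $k=2l$, keep the terms with $i>l$, and use $f(y_i)-f^*\ge e_{2l}$ together with \eqref{harmonic}. With $q=(1+3\nu)/2\le2$, the result is
\[
e_{2l}\le4\sqrt6\,BH^{\frac1{1+\nu}}e_l^{\frac\nu{1+\nu}}\,l^{-\frac q{1+\nu}}.
\]
In terms of $E_l=e_ll^q/(HB^{1+\nu})$, this implies $E_{2l}\le40E_l^{\nu/(1+\nu)}$.

Since $u_1=0$, we have $y_1=x_0$. Thus $e_0\le B\|g_1\|$, and \eqref{harmonic} with $I=\{1\}$ gives $e_0\le16HB^{1+\nu}$. So $E_1\le16$. By induction, $E_l\le1600$ whenever $l$ is a power of two. The bound \eqref{rate} follows by taking such an $l$ in $(k/2,k]$.
\end{proof}

The method uses none of $H$, $\nu$ and $B$, and $\delta$ affects the cost of $k$ iterations only through a logarithm. The exponent in \eqref{rate} is the one that is optimal for convex functions \cite{NY}.

For a concrete choice of $\Phi$, fix a degree $r\ge0$ and a scale $\varrho>0$, and write $\xi=(x-x_0)/\varrho$. Let $\theta=(a,T_0,\dots,T_r)$, where $a\in\R$ and $T_i$ is an $i$-linear map into $\R^n$ with the Frobenius norm. Put
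\[
\Phi(x)\theta=\frac{a\xi+\sum_{i=0}^rT_i[\xi,\dots,\xi]}{\big(\|\xi\|^2+\sum_{i=0}^r\|\xi\|^{2i}\big)^{1/2}}.
\]
The tensors need not be stored: by \eqref{perceptron}, $u_k(x)$ can be evaluated from inner products in $O(k(n+r))$ operations.

Suppose that $S_0\subseteq\cB(x_0,\varrho)$. The denominator is then at most $\sqrt{r+2}$ on $S_0$. If a polynomial field with coefficient vector $\theta$ satisfies \eqref{cert}, Theorem~\ref{thm_hilbert} therefore applies with $B=\sqrt{r+2}\,\|\theta\|$. For convex or star-convex $f$ and fixed $r$, this gives $B=O(\varrho)$.

Degree two already covers curved valleys. Suppose that near $S_0$ we have $f=\phi\circ c$, where $\phi$ is convex and
\begin{equation}\label{valley}
c(x)=x+Q[x,x],\qquad Q\text{ symmetric bilinear},\qquad Q\big[Q[\cdot,\cdot],\cdot\big]=0 .
\end{equation}
Rosenbrock's function has this form, with $c(x)=(x_1,x_2-x_1^2)$. The field \eqref{hidden} is
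\begin{equation}\label{valleyfield}
v(x)=x-x^*-Q[x-x^*,x-x^*],
\end{equation}
so $B=O(\varrho+\varrho^2\|Q\|_F)$. The method knows neither $\phi$ nor $Q$, and the bound does not depend on $n$.

\subsection{A polynomial-time method for polynomial fields}\label{sec_poly}

We now allow $f$ to be nonsmooth. Let $\cB=\cB(0,1)$ and $S=\{x:f(x)\le f(x_0)+\epsilon\}$, and assume that $S\subseteq\cB$. On $2\cB$, let $f$ be $G$-Lipschitz and $\rho$-weakly convex. Precisely, at $y\in2\cB$ the oracle returns $f(y)$ and a vector $g(y)$ with $\|g(y)\|\le G$ and
\begin{equation}\label{weak}
f(z)\ge f(y)+\ip{g(y)}{z-y}-\tfrac\rho2\|z-y\|^2\qquad\forall z\in2\cB .
\end{equation}
Fix a degree $r$ and put $p=n\binom{n+r}{r}$. For $\theta\in\R^p$, let $v_\theta$ be the polynomial field of degree at most $r$ with monomial coefficients $\theta$.

We use Vaidya's cutting-plane method \cite{Vai} in the following form. Given $0<\eta<R$, it proposes $O(p\ln(2pR/\eta))$ points $\theta_k\in\R^p$, with a polynomial number of arithmetic operations for each. If each proposal is answered by a vector $a_k\ne0$, then the final set
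\[
\{\theta\in[-R,R]^p:\ip{a_k}{\theta-\theta_k}\ge0\ \text{ for all }k\}
\]
contains no ball of radius $\eta$.

\begin{theorem}\label{thm_poly}
Let $B\ge1$. Suppose that some $\theta^*$ with $\|\theta^*\|_\infty\le B$ satisfies
\[
f(y)-f^*\le\ip{g(y)}{v_{\theta^*}(y)}\qquad\forall y\in S.
\]
Put $\Lambda=\ln(2^{r+2}pB)+\ln(1+(G+\rho)/\epsilon)$. Given $r,B,G,\rho$ and $\epsilon$, a deterministic method finds an $\epsilon$-solution with $O(p\Lambda^3)$ oracle calls. For fixed $r$, its number of arithmetic operations is polynomial in $n$, $B$ and $\Lambda$.
\end{theorem}

\begin{proof}
The point $x_0$ is a $2G$-solution. It suffices to turn a $\Gamma$-solution $x\in S_0$, with $\Gamma>\epsilon$, into a $\Gamma/2$-solution in $S_0$, and to repeat this $O(\Lambda)$ times. We first show that, for any $\theta$ with $\|\theta\|_\infty\le2B$, we can find with $O(\Lambda)$ calls a point
\begin{equation}\label{counter}
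y\in S\quad\text{with}\quad\ip{g(y)}{v_\theta(y)}\le\Gamma/4 .
\end{equation}

\emph{An approximate orbit.} Put $M=2^{r+1}pB$. The field $v_\theta$ is bounded by $M$ on the complex ball of radius $2$. By Cauchy's estimate, it is $2M$-Lipschitz on the complex ball of radius $3/2$. For an initial point in $\cB$, Picard iteration shows that the solution of $\dot z=-v_\theta(z)$ is holomorphic for $|t|\le1/(2M)$, with $\|\dot z\|\le M$. The $i$th Taylor coefficient of $\dot z$ thus has norm at most $M(2M)^i$.

Let $\gamma$ be the Taylor polynomial of $z$ of degree $q\ge1$. On $[0,1/(4M)]$ we have $\|\dot\gamma-\dot z\|\le2^{1-q}M$ and $\|\gamma-z\|\le2^{-q-1}$. Hence $\gamma$ stays in $\frac32\cB$, and
\begin{equation}\label{residual}
\|\dot\gamma\|\le2M,\qquad\|\dot\gamma+v_\theta(\gamma)\|\le3M2^{-q}.
\end{equation}
Starting from $x$, concatenate such pieces until an endpoint leaves $\cB$ or the total time exceeds $8$. Denote the resulting curve again by $\gamma$. It has $O(M)$ pieces. The coefficients of each are computed recursively from the differential equation, in a number of operations polynomial in $p$ and $q$. Choose $q$ and $\ln(1/h_0)$ of order $\Lambda$ so that
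\[
3GM2^{-q}+(2\rho+4G)M^2h_0\le\epsilon/8 .
\]

\emph{The search.} Call $t$ admissible if $f(\gamma(t))\le f(x)-t\Gamma/8$. The initial time is admissible and the final time is not. With $O(\Lambda)$ calls, bisection finds an admissible $t$ and an inadmissible $t+h$, where $0<h\le h_0$. Put $z=\gamma(t)$ and $y=\gamma(t+h)$. Then $f(z)-f(y)<h\Gamma/8$ and $\|z-y\|\le2Mh$. In particular $f(y)\le f(x)+2GMh\le f(x_0)+\epsilon$, so $y\in S$. By \eqref{residual},
\[
\|(z-y)/h-v_\theta(y)\|\le3M2^{-q}+4M^2h .
\]
Combining this with \eqref{weak} gives
\[
\ip{g(y)}{v_\theta(y)}\le\Gamma/8+2\rho M^2h+G(3M2^{-q}+4M^2h)\le\Gamma/4,
\]
which is \eqref{counter}.

\emph{The cuts.} Run Vaidya's method with $R=2B$ and $\eta=\min\{B,\Gamma/(4Gp)\}$. Answer a proposal outside the box by a face of the box. For any other proposal $\theta$, find $y$ as in \eqref{counter}. Answer with the coefficient vector of the linear form $\theta'\mapsto\ip{g(y)}{v_{\theta'}(y)}$, and end the run if this vector is zero.

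Suppose that none of the points $y$ is a $\Gamma/2$-solution. Then each of them satisfies, for all $\theta'\in\cB(\theta^*,\eta)$,
\[
\ip{g(y)}{v_{\theta'}(y)}>\Gamma/2-Gp\eta\ge\Gamma/4\ge\ip{g(y)}{v_\theta(y)}.
\]
So every answer is nonzero and the ball $\cB(\theta^*,\eta)$ survives all cuts, a contradiction. The best of $x$ and the points $y$ is therefore a $\Gamma/2$-solution in $S_0$. The run uses $O(p\Lambda^2)$ calls.
\end{proof}

For $r=1$ the theorem covers convex and star-convex functions with bounded level sets, and the cuts are analogous to those of \cite{AFSZ,EVI}. For $r=2$ it covers the functions $\phi\circ c$ with $c$ as in \eqref{valley} and $\phi$ an arbitrary nonsmooth convex function. Indeed, they are weakly convex on bounded sets, and the field \eqref{valleyfield} works for every subgradient. No sharpness or growth condition is needed.

\section{Lower complexity bounds}\label{sec_lower}

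In this section $\nu=1$, and $C$ denotes an absolute constant.

\begin{theorem}\label{thm_lower}
\begin{itemize}
\item[a)] Let $m$ be sufficiently large and $1\le P\le m$. There is a class of functions satisfying the hypotheses of Theorem~\ref{thm_list}, with one list of fields and with
\[
n\le m+CP\ln m,\qquad\ln N\le CP\ln m,\qquad K(s)\le CPm^3\ln^7m,
\]
on which every deterministic method needs at least $P(m-1)$ oracle calls to find an $\epsilon$-solution.
\item[b)] For every sufficiently large $n$, there is a convex family satisfying the hypotheses of Theorem~\ref{thm_family}, with $\epsilon\ge1$ and $H,R,1/s\le n^C$, on which every deterministic method needs $\Omega(n^2/\ln n)$ oracle calls to find a $2\epsilon$-solution.
\end{itemize}
\end{theorem}

In a), take $P$ of order $\ln N$ and $m$ of order $\min\{n,(K/P)^{1/3}\}$, up to logarithms, and add dummy variables if necessary. This shows that \eqref{listbound} is optimal up to logarithmic factors when $n\ge\ln N$ and $K\ge(\ln N)^4$.

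The hard functions have $P$ stages that share the same $m$ coordinates. In each stage the method must find one special coordinate, and it can exclude only one candidate per call. The special coordinate leads to a hidden point, and reaching that point exposes the next stage. A stage thus costs $m-1$ calls but adds only $O(\ln m)$ to $\ln N$.

We use a local smoothing of the maximum, in the manner of Guzm\'an and Nemirovski \cite{GN}. For $a\in\R^M$, $M\ge3$, put $q=1+1/\ln M$ and
\[
\sm(a)=\max\Big\{\ip\lambda a-\tfrac12\|\lambda\|_q^2:\ \lambda\ge0,\ \textstyle\sum_i\lambda_i=1\Big\}.
\]
Then $\max a-\frac12\le\sm(a)\le\max a$, and $\sm'(a)$ is the maximizer $\lambda$. The function $\frac12\|\cdot\|_q^2$ is $(q-1)$-strongly convex in $\|\cdot\|_q$, so
\[
\|\sm'(a)-\sm'(b)\|_1\le e^2\ln M\,\|a-b\|_\infty .
\]
Its partial derivatives on the simplex lie in $[0,1]$. Hence the maximizer is supported on the entries with $a_i\ge\max a-1$, which we call \emph{active}. Deleting inactive entries, with $q$ kept fixed, changes neither the value nor the gradient.

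\begin{proof}[Proof of Theorem~\ref{thm_lower}.a)]
\emph{Construction.} Put
\[
\mu=8m,\qquad A=20m\ln m,\qquad D=3PA,\qquad\ell=\lceil3\log_2m\rceil+1 .
\]
The variable is $x=(w,z_1,\dots,z_P)$, where $w$ ranges over the subspace of $\R^m$ with $\sum_iw_i=0$, and $z_k\in\R^\ell$. We start at $x_0=0$. Let $Z$ be the product of the simplex $\{w:w_i\ge-\mu\ \forall i\}$ and the $P$ balls $\{\|z_k\|\le10D\sqrt\ell\}$.

Call the points of $\{0,10D\}^\ell$ \emph{keys}. Give each key $c$ a label $\iota(c)\in[m]$, using every label more than $m^2$ times. An instance is specified by keys $c=(c_1,\dots,c_P)$ and bijections $\pi_k:[m]\setminus\{\iota(c_k)\}\to[m-1]$. Write $d_k=\|z_k-c_k\|/D$.

Let $\sigma(t)=t$ for $t\le0$ and $\sigma(t)=\mu\ln(1+t/\mu)$ for $t\ge0$, and let $\psi(d)=d^2/(1+d^2)$. Fix nonincreasing $C^2$ functions $\chi,\zeta:[0,\infty)\to[0,1]$ such that
\begin{itemize}
\item $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$;
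\item $\zeta=1$ on $[0,1]$, $\zeta=0$ on $[4,\infty)$, and $\zeta'\le-1/4$ on $[2,3]$.
\end{itemize}
Let $a(x)$ be the vector with the constant entry $a_0=-2PA$ and, for each stage $k\in[P]$, the entries
\begin{align*}
a_{k,i}&=\sigma(w_i)-2\pi_k(i)-kA-D\chi(d_k)\qquad(i\in[m],\ i\ne\iota(c_k)),\\
a_{k,0}&=m\psi(d_k)-4m-kA-D\chi(d_k).
\end{align*}
Define
\begin{equation}\label{hard}
f_{c,\pi}(x)=\sm(a(x))-m\sum_{k=1}^P\zeta(d_k)+\tfrac12\dist(x,Z)^2 .
\end{equation}
The gradients of the entries are bounded and Lipschitz, with absolute constants. Hence the first two terms of \eqref{hard} together have gradient of norm at most an absolute constant $G\ge1$, and \eqref{holder} holds with $H\le C\ln m$. Moreover,
\begin{equation}\label{range}
f_{c,\pi}(x_0)\le0,\qquad f_{c,\pi}(0,c)\le-2PA,\qquad
f_{c,\pi}\ge-2PA-Pm-\tfrac12\ge-D .
\end{equation}
We take $\Delta=D$ and $\epsilon=PA/4$.

\emph{Descent fields.} Call $x$ \emph{near} if $\dist(x,Z)\le G+1$. At a near point, $w_i\le m\mu$ and $d_k\le21\sqrt\ell$, and so
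\begin{equation}\label{sigmabound}
\sigma(w_i)\le\mu\ln(1+m)\le A-4m-2 .
\end{equation}
In particular, all entries are negative there. The entries of any stage with $d_k\le2$ are below $-D$, and hence inactive.

Call $x$ \emph{terminal} for $c$ if it is near and $d_k<2$ for all $k$. Then $f_{c,\pi}(x)\le-2PA+(G+1)^2/2$, so $x$ is an $\epsilon$-solution by \eqref{range}. Set $u^c(x)=0$ at terminal points.

At other points we define $u^c(x)$ in three cases. Let $n_k$ be the unit vector along $z_k-c_k$ in the $k$th block. Every entry of $a$ and every term of \eqref{hard} has nonnegative derivative along $n_k$; for the last term this holds because $Z$ is a product and $c_k$ lies in its $k$th factor.
\begin{enumerate}
\item If $x$ is not near, let $u^c(x)$ be the gradient of $\dist(\cdot,Z)$. The derivative of $f_{c,\pi}$ along it is at least $\dist(x,Z)-G\ge1$.

\item If $x$ is near and some $d_k$ lies in $[2,3]$, let $u^c(x)=n_k$ for the first such $k$. The derivative is at least $m/(4D)$, owing to the term $-m\zeta(d_k)$.

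\item Otherwise let $k$ be the first index with $d_k>3$. Earlier stages are inactive. Since $a_{k,0}\ge-4m-kA$, later stages and $a_0$ are inactive by \eqref{sigmabound}. An active entry $a_{k,i}$ with $i\ge1$ must have $w_i\ge-4m$, and hence $\sigma'(w_i)(w_i+\mu)\ge4m$. Let $\bar w$ be the vertex of the simplex with $\bar w_i=-\mu$ for all $i\ne\iota(c_k)$. Then $\|w-\bar w\|\le16m^2$. Put
\[
u^c(x)=\frac1{\sqrt2}\Big(\frac{w-\bar w}{16m^2}+n_k\Big).
\]
Along this vector, each active $a_{k,i}$ with $i\ge1$ has derivative at least $1/(4\sqrt2\,m)$. The entry $a_{k,0}$ has derivative $m\psi'(d_k)/(\sqrt2D)\ge m/(CD\ell^{3/2})$. The last two terms of \eqref{hard} have nonnegative derivatives.
\end{enumerate}
Since $P\le m$, all three cases give
\begin{equation}\label{slope}
\ip{f_{c,\pi}'(x)}{u^c(x)}\ge s:=\frac1{Cm\ln^{5/2}m}
\end{equation}
at every nonterminal point. The field $u^c$ is bounded by one and does not depend on $\pi$. The $N=2^{\ell P}$ fields $u^c$ thus form the required list, and $K=HD/s^2\le CPm^3\ln^7m$. We also note that no $d_k$ decreases along $u^c$. In case 1 this follows again from the product structure of $Z$.

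\emph{The adversary.} Divide the first $P(m-1)$ queries into $P$ consecutive groups of size $m-1$. At the $t$th query of group $k$, consider the indices not yet ranked in this group. Choose one, $i$, with the largest $w_i$, and give it the rank $\pi_k(i)=t$. Answer the query from \eqref{hard}, keeping only the stages before $k$ and the ranked entries of stage $k$, and omitting all terms that involve $d_k,\dots,d_P$.

At the end of the group one index is unranked. Choose a key $c_k$ with that label whose distance from the $k$th block of every query so far exceeds $4D$. This is possible because there are at most $m^2$ queries and each excludes at most one key.

We check that the answers agree with the final function. At a query of group $k$ we have $d_{k'}>4$ for all $k'\ge k$, so the corresponding terms in $\chi$ and $\zeta$ vanish nearby. The largest coordinate $\hat w\ge0$ of $w$ is attained at a ranked index. Some retained entry is therefore at least
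\begin{equation}\label{retained}
\sigma(\hat w)-2(m-1)-kA .
\end{equation}
An unranked entry $a_{k,i}$, $i\ge1$, is at least $2$ below the entry just ranked. The entries $a_{k',0}$ with $k'\ge k$ are at most $-3m-kA$. All other omitted entries, including $a_0$, are at most $\sigma(\hat w)-(k+1)A$. So every omitted entry is inactive, and the answers are correct.

By \eqref{retained}, the value at each of these queries is at least $-PA-Pm-2m$. By \eqref{range}, none of them is an $\epsilon$-solution. Counting the output of the method as one more query proves a).
\end{proof}

The functions \eqref{hard} do not yet form a benign convex family, since a mixture with different keys may have poor stationary points. We add a deep well that only an almost pure mixture can use.

\begin{proof}[Proof of Theorem~\ref{thm_lower}.b)]
\emph{Construction.} Take $m=\lfloor n/2\rfloor$ and $P=\lfloor m/\ell\rfloor$ above. Add one real variable $t$, and dummy variables to reach dimension $n$. Put $b_c(x)=\prod_k\chi(d_k)$. These functions have disjoint supports, and $\|b_c'\|\le C\sqrt P/D\le G$.

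Let $\beta=s/(10G)$ and $W=8D/\beta$. Choose a $C^2$ function $\vartheta:\R\to[0,W+3]$ with $0\le\vartheta'\le1$, with $|\vartheta''|\le C$, and with $\vartheta(t)=t$ on $[1,W+2]$. Let $\cF$ be the convex hull of the functions
\[
F_{c,\pi}(x,t)=f_{c,\pi}(x)+\vartheta(t)\big(1-\beta-b_c(x)\big)+\tfrac12\dist(t,[3,W])^2 .
\]
The starting point is $(0,3)$, where every member is at most $3$. The gradients of all members have a Lipschitz constant polynomial in $n$. The distance terms force a minimizer to exist within a polynomial radius.

\emph{Every $F\in\cF$ is $(3D,s')$-benign}, where $s'=D/(W+3)<\beta/8$. Let $\lambda_c$ be the total weight that $F$ gives to the keys $c$. Fix $c$ with the largest weight, and put
\[
\tau=\lambda_c-1+\beta,\qquad b=\sum_{c'}\lambda_{c'}b_{c'}.
\]
The supports are disjoint, so $b\le\lambda_c$ and
\begin{equation}\label{Flower}
F\ge-D-\max\{\tau,0\}(W+3).
\end{equation}
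If $\tau\le s'$, then $F\ge-2D$, and every point of the initial level set is a $3D$-solution.

Suppose that $\tau>s'$, so that $\lambda_c>1-\beta$, and let $\|F'(x,t)\|<s'$. With $\Pi$ the projection onto $[3,W]$,
\begin{equation}\label{dt}
\partial_tF=\vartheta'(t)(1-\beta-b(x))+t-\Pi(t).
\end{equation}
It follows that $t\in[1,W+2]$, where $\vartheta'(t)=1$. If $x$ lies in the support of some $b_{c'}$ with $c'\ne c$, then $1-\beta-b(x)\ge1/2$, and \eqref{dt} forces $t<3$. In every case, then, the functions $b_{c'}$ with $c'\ne c$ contribute at most $3\beta G$ to the gradient in $x$.

Next, all functions \eqref{hard} share their last term. So the gradient of their mixture is within $2\beta G$ of the gradient of a mixture of functions with keys $c$. Finally, $-b_c$ has nonnegative derivative along $u^c$. If $x$ were not terminal for $c$, then \eqref{slope} would show that the derivative of $F$ along $u^c$ is at least $s-5\beta G=s/2>s'$.

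Hence $x$ is terminal and $b(x)=\lambda_c$. Now \eqref{dt} reads $\partial_tF=-\tau+t-\Pi(t)$, which forces $t>W$. Every function \eqref{hard} is at most $(G+1)^2/2$ at a near point. Therefore
\[
F(x,t)\le(G+1)^2/2-\tau W+2 .
\]
Comparison with \eqref{Flower} shows that $(x,t)$ is a $3D$-solution.

\emph{Hardness.} Use the adversary from a). At each of the first $P(m-1)$ queries we have $d_P>4$, so $b_c$ vanishes nearby. The adversary can therefore answer for $F_{c,\pi}$, and the value at each of these queries is at least $-D$. On the other hand, $F_{c,\pi}(0,c,W)\le-\beta W=-8D$. No query is a $6D$-solution, and $P(m-1)=\Omega(n^2/\ln n)$. This proves b) with $\epsilon=3D$.
\end{proof}

\section{Concluding Remarks}

A convex family of benign functions can be minimized globally with a number of oracle calls that is polynomial in the dimension and logarithmic in all other parameters. For deterministic methods, the worst case over such families is $n^2$ up to logarithmic factors. The reason is that a convex family has a short list of descent fields, and a wrong field can be refuted by bisection along its orbit. When the fields lie in a linear space, the same mechanism gives the accelerated rate without problem parameters, and gives polynomial running time for polynomial fields.

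The results have limits. We treated unconstrained problems without a composite term. Theorems~\ref{thm_list} and~\ref{thm_family} bound oracle calls only. Even with the perceptron rule, computing an orbit may cost far more than a gradient step, and we have not tested the methods numerically. The lower bounds are for deterministic methods and $\nu=1$, and we proved the optimality of the term $n^{2/3}K^{1/3}$ only in its version for lists of fields. It would be interesting to know whether Theorem~\ref{thm_family} extends to families in which only the second-order stationary points are nearly optimal.

\begin{thebibliography}{99}\small
\bibitem{Ahu} M.~\c{S}.~Ahunbay. First-order (coarse) correlated equilibria in non-concave games. arXiv:2403.18174, 2024.
\bibitem{AFSZ} I.~Anagnostides, G.~Farina, T.~Sandholm and B.~H.~Zhang. A polynomial-time algorithm for variational inequalities under the Minty condition. arXiv:2504.03432, 2025.
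\bibitem{BSH} A.~Barik, S.~Sra and J.~Honorio. Invex programs: first order algorithms and their convergence. arXiv:2307.04456, 2023.
\bibitem{BM} A.~Ben-Israel and B.~Mond. What is invexity? \emph{J. Austral. Math. Soc. Ser. B}, 28:1--9, 1986.
\bibitem{CDHS} Y.~Carmon, J.~C.~Duchi, O.~Hinder and A.~Sidford. Lower bounds for finding stationary points I. \emph{Math. Program.}, 184:71--120, 2020.
\bibitem{CLY} X.~Chen, Y.~Li and M.~Yannakakis. Computing a fixed point of contraction maps in polynomial queries. In \emph{STOC}, 2024.
\bibitem{FHH} I.~Fatkhullin, N.~He and Y.~Hu. Stochastic optimization under hidden convexity. arXiv:2401.00108, 2024.
\bibitem{GLZ} S.~Ghadimi, G.~Lan and H.~Zhang. Generalized uniformly optimal methods for nonlinear programming. arXiv preprint, August 2015.
\bibitem{GN} C.~Guzm\'an and A.~Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. \emph{J. Complexity}, 31:1--14, 2015.
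\bibitem{Han} M.~A.~Hanson. On sufficiency of the Kuhn--Tucker conditions. \emph{J. Math. Anal. Appl.}, 80:545--550, 1981.
\bibitem{HSS} O.~Hinder, A.~Sidford and N.~S.~Sohoni. Near-optimal methods for minimizing star-convex functions and beyond. In \emph{COLT}, 2020.
\bibitem{Lan} G.~Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. \emph{Math. Program.}, 149:1--45, 2015.
\bibitem{LV} J.~C.~H.~Lee and P.~Valiant. Optimizing star-convex functions. In \emph{FOCS}, 2016.
\bibitem{ML} J.~E.~Mart\'inez-Legaz. What is invexity with respect to the same $\eta$? \emph{Taiwanese J. Math.}, 13:753--755, 2009.
\bibitem{MBGM} D.~Mart\'inez-Rubio, B.~Bullins, C.~Guzm\'an and M.~Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880, 2026.
\bibitem{Mat} J.~Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.
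\bibitem{NY} A.~S.~Nemirovski and D.~B.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{Nes} Y.~Nesterov. Universal gradient methods for convex optimization problems. \emph{Math. Program.}, 152:381--404, 2015.
\bibitem{Nov} A.~B.~J.~Novikoff. On convergence proofs on perceptrons. In \emph{Symposium on the Mathematical Theory of Automata}, 1962.
\bibitem{Rou} T.~Roughgarden. Intrinsic robustness of the price of anarchy. \emph{J. ACM}, 62(5), 2015.
\bibitem{Rus} A.~Rusciano. A Riemannian corollary of Helly's theorem. \emph{J. Convex Anal.}, 27, 2020.
\bibitem{Vai} P.~M.~Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.}, 73:291--341, 1996.
\bibitem{Vav} S.~A.~Vavasis. Black-box complexity of local minimization. \emph{SIAM J. Optim.}, 3:60--80, 1993.
\bibitem{YFL} P.~Yue, C.~Fang and Z.~Lin. On the lower bound of minimizing Polyak--\L ojasiewicz functions. In \emph{COLT}, 2023.
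\bibitem{EVI} B.~H.~Zhang, I.~Anagnostides, E.~Tewolde, R.~E.~Berker, G.~Farina, V.~Conitzer and T.~Sandholm. Expected variational inequalities. arXiv:2502.18605, 2025.
\end{thebibliography}
\end{document}
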